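# Scalar curvature integrals under a lower Ricci bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complete Riemannian $n$-manifold with $\mathrm{Ric}\ge-(n-1)$ and $\operatorname{Vol}B_1(p)\ge v>0$ satisfies $\int_{B_1(p)}|\mathrm{Ric}|\le C(n,v)$. This proves the noncollapsed conjecture of Naber, and answers Yau's question on scalar curvature integrals for manifolds of Euclidean volume growth. When $\mathrm{Ric}\ge0$, we bound the normalized integral at every radius linearly in the asymptotic volume deficit, with the sharp first-order coefficient.

## 1. Introduction

Let $(M^n,g)$, $n\ge3$, be complete, connected and without boundary, with scalar curvature $S$. Write $|U|$ for volume and $\omega_n$ for the volume of the Euclidean unit ball. Put
$$I_p(r)=\int_{B_r(p)}S,\qquad v_p(r)=\frac{|B_r(p)|}{\omega_nr^n}.$$
When $\mathrm{Ric}\ge0$, put $V_M=\lim_{r\to\infty}v_p(r)$. Yau [Ya] asked whether $r^{2-n}I_p(r)$ is then bounded. Naber [Na, Conjecture 2.18] conjectured a uniform local bound under a lower Ricci bound and a lower volume bound.

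**Known results for $\sec\ge0$.** Petrunin [Pe] proved $I_p(r)\le C(n)r^{n-2}$. Hu [H1] and Xu [X1] computed the limit in dimension three. For $V_M>0$ it is
$$\lim_{r\to\infty}I_p(r)/r=8\pi(1-V_M).\tag{1.1}$$
Xu also proved existence of the limit in all dimensions, and sharp bounds for $n\le6$. Jiang and Li [JLi] proved $I_p(r)\le C(n)(1-V_M)r^{n-2}$. Hu [H2] found the sharp first-order coefficient $2n\omega_n$ as $V_M\to1$, with a quadratic remainder.

**Known results under a Ricci bound.** Yau's question has a negative answer when $V_M=0$ [HZ, X2, Ch]. In the noncollapsed case, Jiang and Naber bounded $\int|\mathrm{Ric}|^q$ for $q<1$ (see [Na, CM]). The case $q=1$ was proved for polarized Kähler manifolds by Liu and Székelyhidi [LS], and for all Kähler manifolds by Jiang and Liu [JL].

For $n=3$, $\mathrm{Ric}\ge0$ and $V_M>0$, a weighted form of (1.1) is known [CXZ], as is the inequality $\liminf I_p(r)/r\ge8\pi(1-V_M)$ [CLL]. Unweighted upper bounds have required additional hypotheses, such as a pole or quadratic curvature decay; see the account in [H2].

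**New results.** We replace sectional curvature by Ricci curvature in every dimension, assuming only noncollapsing.

**Theorem A.** *If $\mathrm{Ric}\ge-(n-1)g$ and $|B_1(p)|\ge v>0$, then*
$$\int_{B_1(p)}|\mathrm{Ric}|\le C(n,v).$$

**Theorem B.** *Suppose $\mathrm{Ric}\ge0$ and $V_M\ge v>0$.*

1. *For all $p$ and $r$, one has $I_p(r)\le C(n,v)(1-V_M)r^{n-2}$.*
2. *For every $\epsilon>0$ there is $\gamma(n,\epsilon)>0$ such that, if $1-V_M\le\gamma(n,\epsilon)$, then for all $p$ and $r$,*
$$2n\omega_n(1-v_p(r))-\epsilon(1-V_M)\le \frac{I_p(r)}{r^{n-2}}\le(2n\omega_n+\epsilon)(1-V_M).$$

Noncollapsing cannot be dropped, by [HZ, X2, Ch]. The coefficient $2n\omega_n$ is optimal, by the examples in [H2]. For $n=3$ it equals $8\pi$, so (1.1) holds to first order in $1-V_M$ under $\mathrm{Ric}\ge0$ alone. We do not claim an exact limit for fixed $V_M<1$.

**Method.** Gauss–Bonnet on the level surfaces of $n-2$ harmonic functions controls the scalar curvature only after weighting by their Jacobian. The main step shows that the Jacobian stays close to $1$ on most of the *scalar curvature measure*. It combines cone splitting with a Carleson estimate, inside an induction on scales that carries both upper and lower bounds for this measure.

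The level-set method goes back to [Pe, St], among others. Lemma 3.1 and Proposition 3.2 are variants of the transformation and sharp cone-splitting theorems of [CN, CJN]. Section 5 uses the neck theorems of [CJN], following the general scheme of [JN, JL]. The linearization in Section 6 parallels [H2].

## 2. Preliminaries

### 2.1. Notation and standard estimates

Assume $\mathrm{Ric}\ge-\kappa g$ with $\kappa\ge0$, and put
$$\widehat{\mathrm{Ric}}=\mathrm{Ric}+2\kappa g,\qquad \hat S=S+2n\kappa,\qquad d\mu=\hat S\,dV.$$
Then $\widehat{\mathrm{Ric}}\ge\kappa g$ and $\pm\mathrm{Ric}\le\widehat{\mathrm{Ric}}$. Write $\operatorname{av}_B$ for the average over $B$. Define
$$\Gamma(f,f')=\langle\nabla^2f,\nabla^2f'\rangle+\widehat{\mathrm{Ric}}(\nabla f,\nabla f'),\qquad\Gamma(f)=\Gamma(f,f),$$
$$Q_{x,r}(f)=\operatorname{av}_{B_r(x)}|\nabla f|^2,\qquad \Sigma_{x,r}(f)=r^2\operatorname{av}_{B_r(x)}\Gamma(f).$$
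For harmonic $f,f'$, Bochner's formula gives
$$\tfrac12\Delta\langle\nabla f,\nabla f'\rangle=\Gamma(f,f')-2\kappa\langle\nabla f,\nabla f'\rangle,\qquad |\Delta\langle\nabla f,\nabla f'\rangle|\le6\sqrt{\Gamma(f)\Gamma(f')}.\tag{2.1}$$
Constants $C,c>0$ depend only on $n$ and on any parameters shown as subscripts.

We use the usual consequences of a lower Ricci bound: volume doubling, the Poincaré, Sobolev, mean value and maximal inequalities, the gradient estimate, and Cheeger–Colding cutoffs. We also use these facts about noncollapsed Gromov–Hausdorff convergence; see [CC] and [CJN, §4].

- Volume converges, and a ball of almost maximal volume is almost Euclidean.
- Limit cones have no boundary. In particular, a limit cone that splits off $\mathbb R^{n-1}$ is $\mathbb R^n$.
- Bounded harmonic functions subconverge to harmonic functions, locally uniformly and locally in $W^{1,2}$. Every affine function on a Euclidean limit ball arises in this way.

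On an almost Euclidean ball $B_R$, truncation and the Sobolev inequality give the standard estimate
$$\operatorname{av}_{B_R}(|h|+R|\nabla h|)\le CR^{2-n}|\Delta h|(B_R)\qquad(h\in W^{1,2}_0(B_R)).\tag{2.2}$$
Comparing a function $F$ with its harmonic replacement, we obtain, for $r\le R/2$ and any constant $F_0$,
$$r\operatorname{av}_{B_r}|\nabla F|\le C\frac rR\operatorname{av}_{B_R}|F-F_0|+C\Big(\frac Rr\Big)^nR^2\operatorname{av}_{B_R}|\Delta F|.\tag{2.3}$$
If $f$ is harmonic on $B_{2r}(x)$, $\kappa r^2\le1$ and $F_0\ge0$, then (2.1) gives
$$\Sigma_{x,r}(f)+\sup_{B_r}(|\nabla f|^2-F_0)_+\le C\operatorname{av}_{B_{2r}}\big||\nabla f|^2-F_0\big|+C\kappa r^2Q_{x,2r}(f).\tag{2.4}$$
Also $\sup_{B_r}|\nabla f|\le C\operatorname{av}_{B_{2r}}|\nabla f|$ whenever $\Delta f$ is constant.

### 2.2. A volume deficit

Let $j_x$ be the Jacobian of $\exp_x$, extended by zero beyond the cut locus. Let $j^\kappa$ be the Jacobian in the space form with $\mathrm{Ric}=-\kappa g$. Write $d_x=d(x,\cdot)$. The measure $m_x=n-\Delta(d_x^2/2)$ satisfies $m_x\ge-C\kappa d_x^2$. For $\kappa r^2\le c$, define
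$$\mathcal D(x,r)=\kappa r^2+\int_{T_xM}e^{-|\xi|}(j^\kappa-j_x)(r\xi)\,d\xi,\qquad w(x,r)=\kappa r^2+r^{-n}\int e^{-d_x/r}\,d|m_x|.$$

**Lemma 2.1.** *One has $\mathcal D(x,0+)=0$ and $cw\le r\partial_r\mathcal D\le Cw$. Moreover,*
$$w(x,r)\le C\big(\mathcal D(x,2r)-\mathcal D(x,r)\big),\qquad \mathcal D(y,r)\le e^{d(x,y)/r}\mathcal D(x,r).$$

*Proof.* The limit follows by dominated convergence. By Bishop's theorem, $j^\kappa(1-j_x/j^\kappa)$ is nonnegative and radially nondecreasing. Hence $r\partial_r\mathcal D\ge2\kappa r^2$. Integration by parts gives
$$r\partial_r\Big(r^{-n}\int e^{-d_x/r}\Big)=-r^{-n}\int e^{-d_x/r}dm_x.$$
Thus $r\partial_r\mathcal D=w+O(\kappa r^2)$, which proves the two-sided bound. The next inequality follows because $w(x,r)\le2^nw(x,s)$ for $r\le s\le2r$.

Differentiating $r^{-n}\int e^{-d(x,y)/r}dy$ in $x$, and using that $j^\kappa$ is radial, gives
$$\nabla_x\mathcal D=\frac1r\int e^{-|\xi|}\frac{\xi}{|\xi|}(j^\kappa-j_x)(r\xi)\,d\xi.$$
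Hence $|\nabla_x\mathcal D|\le\mathcal D/r$. ∎

### 2.3. A divergence identity

Let $u''=(u_3,\dots,u_n)$ be a submersion with Gram matrix $E''_{ij}=\langle\nabla u_i,\nabla u_j\rangle$. Put
$$J=\sqrt{\det E''},\qquad\Gamma''=\sum_{i,j\ge3}(E''^{-1})_{ij}\Gamma(u_i,u_j).$$
The function $\Gamma''$ is unchanged by constant linear changes of $u''$.

Let $T=\ker du''$ and $N=T^\perp$, with local orthonormal frames $e_1,e_2$ and $e_3,\dots,e_n$. Given a unit section $X$ of $T$, complete it locally to an orthonormal frame $X,X'$ of $T$. Set
$$Y_X=(\nabla_XX+\nabla_{X'}X')^T,\qquad Z=\sum_{\alpha\le2}(\nabla_{e_\alpha}e_\alpha)^N+\sum_{i\ge3}(\nabla_{e_i}e_i)^T,\qquad W_X=J(2Y_X+Z).$$

**Lemma 2.2.** *For every such $X$,*
$$|\hat S-\operatorname{div}W_X|\le\mathcal E:=|1-J|\hat S+CJ\Gamma''.$$

*Proof.* Let $\pi_T$ be the projection onto $T$. Normalizing $E''=I$ at a point shows that
$$|\nabla\pi_T|^2+|\nabla\log J|^2+|\operatorname{tr}_N\mathrm{Ric}|+\kappa\le C\Gamma''.$$
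We have $S=2\sec(T)+\sum_{\alpha,i}\sec(e_\alpha,e_i)+\operatorname{tr}_N\mathrm{Ric}$.

By the Gauss equation, $\sec(T)$ differs by $O(\Gamma'')$ from the Gauss curvature of the level surface. That curvature is the surface divergence of $Y_X$, which equals $J^{-1}\operatorname{div}(JY_X)$ by the coarea formula.

Walczak's formula [Wa] gives $\sum_{\alpha,i}\sec(e_\alpha,e_i)=\operatorname{div}Z+O(|\nabla\pi_T|^2)$. Finally, $J\operatorname{div}Z=\operatorname{div}(JZ)+O(J\Gamma'')$. ∎

## 3. Harmonic charts

A *$\delta$-chart at $p$* is a harmonic map $u:B_{100}(p)\to\mathbb R^n$, with Gram matrix $E_{ab}=\langle\nabla u_a,\nabla u_b\rangle$, such that
$$\operatorname{av}_{B_{100}(p)}|E-I|\le\delta,\qquad \mathcal D(\cdot,1)\le\delta\ \text{ on }B_{100}(p).$$
Charts at other scales are defined by rescaling. If $B_{2r}(x)$ is sufficiently close to Euclidean and $\kappa r^2$ is sufficiently small, then every point of $B_r(x)$ has a $\delta$-chart at scale $c_\delta r$.

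In Sections 3 and 4 we fix a $\delta$-chart and use the following conventions.

- The parameter $\delta$ is chosen last, and $o(1)$ denotes a quantity tending to zero with $\delta$.
- Pairs $(x,r)$ have $x\in B_{10}(p)$ and $r\le1$. The corresponding balls are $o(1)r$-close to Euclidean balls.
- *Dyadic* means an integer power of $2$. Sums over radii run over dyadic radii, and $K,L\ge128$ are dyadic.

Put
$$\Theta(x,r)=\max\Big\{\delta r^{1/4},\ \sup_{r\le R\le1}(r/R)^{1/4}\mathcal D(x,R)\Big\}.$$
Then $\kappa r^2\le\Theta\le\delta$, and for $r\le R\le1$,
$$\Theta(x,r)\le\Theta(x,R)\le(R/r)^{1/4}\Theta(x,r),\qquad\Theta(y,r)\le e^{d(x,y)/r}\Theta(x,r).\tag{3.1}$$

Let $\mathcal U=\operatorname{span}(u_1,\dots,u_n)$. Each $Q_{x,r}$ is positive definite on $\mathcal U$, by unique continuation. To *normalize at $(x,r)$* is to replace $u$ by a $Q_{x,r}$-orthonormal basis of $\mathcal U$. With this normalization, put
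$$a(x,r)=\operatorname{av}_{B_r(x)}|E-I|+\kappa r^2.$$
Let $\lambda_1(x,r)\le\dots\le\lambda_n(x,r)$ be the eigenvalues of $\Sigma_{x,r}$ relative to $Q_{x,r}$ on $\mathcal U$. Note that $\lambda_1\ge\kappa r^2$.

Points $y_0,\dots,y_j\in B_r(x)$ are *$\tau r$-independent* if, in an $o(1)r$-approximating Euclidean ball, each has distance at least $\tau r$ from the affine span of its predecessors.

**Lemma 3.1.** *Given $K$ and $\tau$, there is $\epsilon>0$ with the following property. Suppose $2Kr\le1$, $\delta\le\epsilon$ and $a(x,2Kr)\le\epsilon$. If $y_0,\dots,y_j\in B_r(x)$ are $\tau r$-independent, then on some $j$-dimensional subspace of $\mathcal U$,*
$$\Sigma_{x,r}\le C_{K,\tau}\sum_iw(y_i,Kr)\,Q_{x,r}+CK^{-2}\Sigma_{x,Kr}.$$

*Proof.* Scale so that $r=1$, omit $x$, and normalize at radius $2K$. By (2.4), $|\nabla u_a|\le C$ on $B_K$ and $\Sigma_K(u_a)\le C\epsilon$.

We first show that a harmonic function $h$ on $B_{2K}$ which is $Q_4$-orthogonal to $\mathcal U$ satisfies
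$$Q_1(h)+\Sigma_1(h)\le CK^{-2}\Sigma_K(h).\tag{3.2}$$
Put $q=\operatorname{av}_{B_4}|\nabla h|$, $H=\Sigma_K(h)^{1/2}$ and $G=\sup_{B_{K/2}}|\nabla h|$. The mean value and Poincaré inequalities give $G\le C_K(q+H)$.

The functions $g_a=\langle\nabla h,\nabla u_a\rangle$ have mean zero on $B_4$. By Poincaré, (2.3) and (2.1),
$$\operatorname{av}_{B_4}|g_a|\le C\operatorname{av}_{B_{K/2}}|\nabla g_a|+C_K\operatorname{av}_{B_{K/2}}|\Delta g_a|\le CK^{-1}H+C_K\sqrt\epsilon\,(G+H).$$
On $B_4$ we have $|\nabla h|\le C\sum|g_a|+C|E-I|G$. For small $\epsilon$ it follows that $q\le CH/K$. The mean value inequality and (2.4) now give (3.2).

Next, let $F_i$ solve $\Delta F_i=n$ on $B_{4K}$ with boundary values $d_{y_i}^2/2$. Put $w_i=w(y_i,K)\le C\delta$. By (2.2),
$$\|F_i-d_{y_i}^2/2\|_{W^{1,1}(B_{4K})}\le C_Kw_i.$$
Hence $|\nabla F_i|\le C_K$ on $B_{2K}$, and $\int_{B_{2K}}\big||\nabla F_i|^2-2F_i\big|\le C_Kw_i$. Integrating
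$$\tfrac12\Delta(|\nabla F_i|^2-2F_i)=|\nabla^2F_i-g|^2+\mathrm{Ric}(\nabla F_i,\nabla F_i)$$
against a cutoff gives
$$\int_{B_K}\big(|\nabla^2F_i-g|^2+\widehat{\mathrm{Ric}}(\nabla F_i,\nabla F_i)\big)\le C_Kw_i.$$

For a unit vector $\xi\in\mathbb R^j$, the harmonic function $\ell=\sum_{i\ge1}\xi_i(F_i-F_0)$ therefore satisfies $\Sigma_K(\ell)\le C_K\sum w_i$. It is $L^1$-close to an affine function with gradient $\sum\xi_i(y_0-y_i)$. By independence and Poincaré, $Q_1(\ell)\ge c_\tau$.

Let $f$ be the $Q_4$-projection of $\ell$ to $\mathcal U$. Then $\Sigma_K(f)\le C_K\epsilon$, so (3.2) gives $Q_1(\ell-f)\le C_K\epsilon$. Hence $Q_1(f)\ge c_\tau/2$, and the linear map $\xi\mapsto f$ is injective. By (3.2) again,
$$\Sigma_1(f)\le2\Sigma_1(\ell)+2\Sigma_1(\ell-f)\le C_K\Sigma_K(\ell)+CK^{-2}\Sigma_K(f).\qquad∎$$

**Proposition 3.2.** *One has $a(x,r)+\lambda_n(x,r)\le C\Theta(x,r)$.*

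*Proof.* Omit $x$. If $a(2Kr)$ is small, then $Q_r$ and $Q_{Kr}$ agree within a factor $2$. Lemma 3.1 with $j=n$, and (2.3) applied to $E$, give
$$\lambda_n(r)\le C_K\Theta(r)+CK^{-2}\lambda_n(Kr),\qquad a(r)\le CK^{-1}a(Kr)+C'_K\lambda_n(Kr).$$
Thus $b=a+KC'_K\lambda_n$ satisfies $b(r)\le C_K\Theta(r)+CK^{-1}b(Kr)$. Fix $K$ with $CK^{-3/4}\le\frac12$. Then
$$\frac{b(r)}{\Theta(r)}\le C+\frac12\frac{b(Kr)}{\Theta(Kr)}.$$
For $r\ge1/(2K)$, the chart hypothesis and (2.4) give $b\le C\delta\le C\Theta$. Downward induction gives $b\le C\Theta\le C\delta$ at all radii, and this also preserves the required smallness of $a$. ∎

We record some consequences. Normalize at $(x,r)$ and write $\Theta=\Theta(x,r)$. By (2.3) and (2.4),
$$r\operatorname{av}_{B_r(x)}|\nabla E|\le C\Theta,\qquad E\le(1+C\Theta)I\ \text{ on }B_r(x).\tag{3.3}$$
If $d(x,y)\le Kr$ and $r/K\le s\le Kr$, then
$$Q_{y,s}=(1+O_K(\Theta))Q_{x,r}.\tag{3.4}$$
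We therefore pass freely between normalizations on comparable balls. Iteration gives
$$Q_{y,s}\ge c(s/r)^{C\delta}Q_{x,r}\qquad(y\in B_r(x),\ s\le r).\tag{3.5}$$

Put $\mathcal M(y)=\sup_{s\le r}\operatorname{av}_{B_s(y)}|\nabla^2u|$. Poincaré's inequality, summed over scales, gives $|E(y)-\operatorname{av}_{B_s(y)}E|\le Cs\mathcal M(y)$. Take $s=cr(1+r\mathcal M(y))^{-2}$ in (3.5). We find that $E$ is everywhere invertible, with
$$|E(y)^{-1}|\le C(1+r\mathcal M(y))^{C\delta}\qquad(y\in B_r(x)).\tag{3.6}$$

By the maximal inequality, every fixed power of $|E^{-1}|$ has bounded average once $\delta$ is small. The Sobolev–Poincaré inequality and (3.3) give $\operatorname{av}|E-I|^{n/(n-1)}\le C\Theta^{n/(n-1)}$. Also $r^2\operatorname{av}|\nabla^2u|^2\le C\Theta$. Since $E$ is bounded, Hölder's inequality gives, for each fixed $m$,
$$\operatorname{av}_{B_r(x)}\Big((1+|E^{-1}|)^m|E-I|\big(|E-I|+r|\nabla^2u|\big)\Big)=o(1)\Theta.\tag{3.7}$$

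Use the orthonormal frame $e_a=\sum_b(E^{-1/2})_{ab}\nabla u_b$, and put $h_{abc}=\nabla^2u_c(e_a,e_b)$. Write $\simeq$ for equality up to $C(1+|E^{-1}|)^m|E-I||\nabla^2u|$, with $m=m(n)$. Such errors are controlled by (3.7). Since $\nabla_aE_{bc}\simeq h_{abc}+h_{acb}$ and $\sum_ah_{aac}=0$,
$$2h_{abc}\simeq\nabla_aE_{bc}+\nabla_bE_{ac}-\nabla_cE_{ab},\qquad\nabla_c\operatorname{tr}E\simeq2\sum_a\nabla_aE_{ac}.\tag{3.8}$$

Finally, suppose $\Sigma_{x,Lr}(u_a)\le\eta\Theta$ for some index $a$. Then (2.1) and (2.3) give, for every $b$,
$$r\operatorname{av}_{B_{20r}(x)}|\nabla E_{ab}|\le(CL^{-3/4}+C_L\sqrt\eta)\Theta.\tag{3.9}$$

Call $(x,r)$ *heavy* if $r$ is dyadic and $\lambda_{n-1}(x,r)\ge c_0\Theta(x,r)$. The next lemma fixes $c_0$.

**Lemma 3.3.** *There is $c_0(n)>0$ such that, for $x\in B_5(p)$,*
$$\sum_{r\le1,\ (x,r)\text{ not heavy}}\Theta(x,r)\le C\delta.$$

*Proof.* We first show that
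$$t^{-n}|m_y|(B_t(y))\le Ca(y,4t).\tag{3.10}$$
Normalize at $(y,4t)$, subtract constants so that $u(y)=0$, and write $a=a(y,4t)$. By (2.4), the field $\sum u_b\nabla u_b$ has length at most $(1+Ca)d_y$ on $B_{2t}(y)$. Its divergence is $\operatorname{tr}E$.

Let $\phi(d_y)$ be a nonincreasing cutoff, equal to $1$ on $B_t(y)$ and supported in $B_{2t}(y)$. Then $\int\phi\operatorname{tr}E\le(1+Ca)\int|\phi'|d_y$, so
$$\int\phi\,dm_y=n\int\phi-\int|\phi'|d_y\le Cat^n.$$
The lower bound on $m_y$ now gives (3.10).

Let $r$ be dyadic with $8Kr\le1$, and let $y\in B_r(x)$ and $s\le r$. Decomposing into annuli and using (3.10), we get
$$w(y,s)\le C\sum_{s\le t\le4Kr}\frac st\,a(y,t)+C(r/s)^ne^{-Kr/(2s)}w(y,2r).$$
Integration against $ds/s$ gives
$$\mathcal D(y,r)\le C\sum_{t\le4Kr}a(y,t)+CK^{-1}\Theta(x,r).$$

Put $R=8Kr$, normalize at $(x,R)$, and set $a^\sharp=R\operatorname{av}_{B_R(x)}|\nabla E|+\kappa R^2$. Poincaré, (3.5) and Fubini give $\operatorname{av}_{y\in B_r(x)}a(y,t)\le C_K(t/r)^{1/2}a^\sharp$. Averaging over $y$ and using Lemma 2.1, we obtain
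$$\mathcal D(x,r)\le C_Ka^\sharp+CK^{-1}\Theta(x,r).\tag{3.11}$$

Call $r$ a *plateau* if $\Theta(x,r)\le2^{1/8}\Theta(x,r/2)$. By the definition of $\Theta$,
$$\Theta(x,r/2)\le\max\{\mathcal D(x,r),2^{-1/4}\Theta(x,r)\}.$$
So $\Theta(x,r)\le2\mathcal D(x,r)$ at a plateau. Fixing $K=K(n)$ large in (3.11), we get $a^\sharp\ge c\Theta(x,R)$ there.

We claim that $(x,LR)$ is then heavy whenever $LR\le1$, for suitable $L(n)$ and $c_0(n)$. If not, choose $u_1,\dots,u_{n-1}$ to span the first $n-1$ eigendirections at $(x,LR)$. Then (3.9) bounds $\nabla E_{ab}$ for all $(a,b)\ne(n,n)$. The second relation in (3.8) expresses $\nabla E_{nn}$ through these derivatives. Together with $\kappa R^2\le\lambda_1(x,LR)$, this gives
$$a^\sharp\le\big(CL^{-3/4}+C_L\sqrt{c_0}+o(1)\big)\Theta(x,R).$$
Choosing $L$ large and then $c_0$ small gives a contradiction.

Thus, if $(x,t)$ is not heavy, then $r=t/(8KL)$ is not a plateau. Hence
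$$\Theta(x,t)\le C\Theta(x,r)\le C\big(\Theta(x,r)-\Theta(x,r/2)\big),$$
and the sum telescopes. ∎

## 4. Scalar curvature in a chart

Call $(x,r)$ *admissible* if $r$ is dyadic and $d(x,p)+200r\le2$. With $u$ normalized at $(x,r)$, put $d\sigma_{x,r}=\sum_a\Gamma(u_a)\,dV$.

**Theorem 4.1.** *Let $\epsilon>0$ and $\delta\le\delta(n,\epsilon)$. If $(x,r)$ is admissible, then*
$$\Big|\int\phi\,d\mu-\int\phi\,d\sigma_{x,r}\Big|\le\epsilon r^{n-2}\Theta(x,r)\tag{4.1}$$
*for every Lipschitz $\phi$ supported in $B_{20r}(x)$ with $|\phi|\le1$ and $|\nabla\phi|\le1/r$. Moreover, for a constant $A=A(n)$,*
$$\begin{aligned}\mu(B_r(x))&\le Ar^{n-2}\Theta(x,r),\\ \mu(B_{2r}(x))&\ge A^{-1}r^{n-2}\Theta(x,r)\quad\text{if }(x,r)\text{ is heavy}.\end{aligned}\tag{4.2}$$

*Proof.* By Proposition 3.2 and the definition of heavy, (4.1) with $\epsilon\le\epsilon_0(n)$ implies (4.2) for some $A(n)$. Fix this $A$.

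For sufficiently small $r$, depending on $g$ and $u$, (4.2) holds and no admissible pair is heavy. Indeed, $\mu(B_r)=O(r^n)$ and $\lambda_n=O(r^2)$, while $\Theta\ge\delta r^{1/4}$.

By induction it suffices to prove (4.1) at $(x,r)$, assuming (4.2) for all admissible pairs of smaller radius. These include all dyadic pairs $(y,s)$ with $y\in B_{100r}(x)$ and $s\le r/2$.

Normalize at $(x,r)$. Put
$$B=B_{20r}(x),\qquad B^*=B_{40r}(x),\qquad\sigma=\sigma_{x,r},\qquad\nu=\mu+\sigma.$$
The induction hypothesis, a covering argument and Proposition 3.2 give
$$\nu(B_t(z))\le Ct^{n-2}\Theta(z,t)\qquad(z\in B^*,\ t\le40r).\tag{4.3}$$

**Step 1: choosing cone points.** For heavy $(y,s)$ with $y\in B$ and $s\le r/(2K)$, set
$$\bar w_K(y,s)=\frac1{s^{n-2}\Theta(y,s)}\int_{B_{2s}(y)}w(z,Ks)\,d\mu(z).$$
Set $\bar w_K=0$ for all other pairs. Fubini, (4.3) and Lemma 2.1 give
$$\int_B\sum_s\bar w_K(y,s)\,d\nu(y)\le C\int_{B^*}\sum_{s\le r/(2K)}w(z,Ks)\,d\mu(z)\le C\delta\,\mu(B^*).\tag{4.4}$$

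Fix such a heavy pair. By (4.2) and Chebyshev's inequality, the set
$$\{z\in B_{2s}(y):w(z,Ks)\le2A\bar w_K(y,s)\}$$
has $\mu$-measure at least $(2A)^{-1}s^{n-2}\Theta(y,s)$.

In a Euclidean approximation of $B_{2s}(y)$, the $\tau s$-neighbourhood of an $(n-3)$-plane is covered by $C\tau^{3-n}$ balls of radius $\tau s$. By (4.3), its $\mu$-measure is at most $C\tau s^{n-2}\Theta(y,s)$. For small $\tau=\tau(n)$, we can therefore choose successively $\tau s$-independent points $z_0,\dots,z_{n-2}\in B_{2s}(y)$ with
$$\kappa s^2\le w(z_i,Ks)\le C\bar w_K(y,s).\tag{4.5}$$

**Step 2: gradients are controlled with respect to $\mu$.** We prove that, for $f\in\mathcal U$ with $Q_{x,r}(f)=1$,
$$\int_B\big||\nabla f|^2-1\big|\,d\mu\le C\delta\,\mu(B^*)+C\int_{B^*}|\nabla^2f|^2.\tag{4.6}$$

The key is the following inequality. For a fixed large $K=K(n)$ and every heavy pair of Step 1,
$$\Sigma_{y,s}(f)\le\tfrac12\Sigma_{y,Ks}(f)+C\bar w_K(y,s)Q_{y,s}(f)+\frac{Cs^2}{\Theta(y,s)}\big(\operatorname{av}_{B_{2s}(y)}|\nabla^2f|\big)^2.\tag{4.7}$$

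To prove it, give $\mathcal U$ the norm $\|\cdot\|^2=Q_{y,s}$, and abbreviate $\Theta(y,s)$ and $\bar w_K(y,s)$ to $\Theta$ and $\bar w$. Take a cutoff $\chi$ equal to $1$ on $B_s(y)$, supported in $B_{2s}(y)$, with $|\nabla\chi|\le2/s$. Put
$$P(f,f')=\frac{s^2}{|B_s(y)|}\int\chi\,\Gamma(f,f'),\qquad\text{so that}\quad\Sigma_{y,s}\le P\le C\Sigma_{y,2s}.$$
Since $\operatorname{div}\nabla^2f=\mathrm{Ric}(\nabla f,\cdot)$,
$$\int\chi\,\Gamma(f,f')=-\int\nabla^2f(\nabla f',\nabla\chi)+2\kappa\int\chi\langle\nabla f,\nabla f'\rangle.$$
Viewing $P$ also as an operator on $\mathcal U$, we obtain
$$\|Pf\|\le Cs\operatorname{av}_{B_{2s}(y)}|\nabla^2f|+C\kappa s^2\|f\|.\tag{4.8}$$

Apply Lemma 3.1 at radius $2s$, with factor $K/2$, to the points in (4.5). It gives an $(n-2)$-dimensional subspace $\mathcal U''$ on which
$$P\le C_K\bar w\|\cdot\|^2+\Pi,\qquad\Pi:=CK^{-2}\Sigma_{y,Ks}.$$
For large $K$ we have $\Pi\le CK^{-7/4}\Theta\|\cdot\|^2\le\frac{c_0}{100}\Theta\|\cdot\|^2$ on all of $\mathcal U$. If $C_K\bar w\ge c_0\Theta/100$, then (4.7) follows from Proposition 3.2. So assume the opposite.

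Let $\mathcal U'$ be spanned by the top two eigenvectors of $P$. Since the pair is heavy, $P\ge c_0\Theta$ on $\mathcal U'$, whereas $P\le c_0\Theta/50$ on $\mathcal U''$. Hence $f=f'+f''$ with $f'\in\mathcal U'$, $f''\in\mathcal U''$ and $\|f''\|\le2\|f\|$. Because $\Pi(f')\le P(f')/100$,
$$P(f'')\le4C_K\bar w\|f\|^2+2\Pi(f)+\tfrac1{50}P(f').$$
From $P(f')=P(f,f')-P(f'',f')$ and Cauchy–Schwarz,
$$P(f')\le\frac{2\|Pf\|^2}{c_0\Theta}+2P(f'').$$
Together these give
$$P(f)\le C_K\bar w\|f\|^2+C\Pi(f)+C\|Pf\|^2/\Theta.$$
Fix $K$ so that $C\Pi\le\frac12\Sigma_{y,Ks}$. Then (4.8) and $(\kappa s^2)^2/\Theta\le\kappa s^2\le C\bar w$ prove (4.7).

We next sum the last term of (4.7). For each $s\le r/(2K)$, choose a maximal $s$-separated subset of $\{y\in B:(y,s)\text{ heavy}\}$. Let $\mathcal F$ consist of the balls of radius $3s$ about these points, over all such $s$.

Let $z\in B$ and $s\le t\le r$. By (4.2) and (3.1), a member of radius $3s$ inside $B_t(z)$ has $\mu$-measure at least $cs^{n-2}(s/t)^{1/4}\Theta(z,t)$. Members of equal radius have bounded overlap. By (4.3), their total volume is therefore at most $C(s/t)^{7/4}t^n$. Summing over $s$ gives the packing condition
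$$\sum_{B'\in\mathcal F,\ B'\subset B_t(z)}|B'|\le Ct^n.$$

Let $H=|\nabla^2f|1_{B^*}$, and let $MH$ be its uncentred maximal function at these scales. Vitali's lemma and the packing condition give
$$\sum\{|B'|:B'\in\mathcal F,\ \operatorname{av}_{B'}H>\lambda\}\le C|\{MH>\lambda\}|.$$
Integrating against $\lambda\,d\lambda$ gives the Carleson estimate
$$\sum_{B'\in\mathcal F}|B'|(\operatorname{av}_{B'}H)^2\le C\int H^2.$$
By (4.3), the last term of (4.7), summed over heavy $s$ and integrated over $B$ against $\mu$, is at most a constant times the left side.

Put $N_f(y)=\sum_{s\le r}\Sigma_{y,s}(f)$, which is finite by smoothness. We have $Q_{y,s}(f)\le2$. The nonheavy scales and the scales above $r/(2K)$ contribute at most $C\delta$ to $N_f$, by Proposition 3.2 and Lemma 3.3. Sum (4.7), absorb $\frac12N_f$, and use (4.4). This gives
$$\int_BN_f\,d\mu\le C\delta\,\mu(B^*)+C\int_{B^*}|\nabla^2f|^2.$$

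Finally, let $\operatorname{osc}_s$ be the mean oscillation of $|\nabla f|^2$ on $B_s(y)$. By (2.3), $\operatorname{osc}_s\le\frac12\operatorname{osc}_{Ls}+C\Sigma_{y,Ls}(f)$ for a dimensional $L$. Hence
$$\big||\nabla f|^2(y)-1\big|\le C\delta+C\sum_{s\le r}\operatorname{osc}_s\le C\delta+CN_f(y).$$
This proves (4.6).

**Step 3: the error in the divergence identity.** Apply Lemma 2.2 to $u''=(u_3,\dots,u_n)$. We claim that, for every $\epsilon'>0$ and small $\delta$,
$$\int_B\mathcal E\le\epsilon'\mu(B^*)+C_{\epsilon'}\int_{B^*}\sum_{i\ge3}\Gamma(u_i).\tag{4.9}$$
The term $|1-J|\hat S$ is controlled by (4.6) and polarization.

For the other term, let $t\le1/8$ and $U_t=B\cap\{t/2<J\le t\}$. For $y\in U_t$, put $J_s=(\det\operatorname{av}_{B_s(y)}E'')^{1/2}$. Then
$$J_{r/2}=1+O(\delta),\qquad \lim_{s\to0}J_s=J(y),\qquad|\log J_{s/2}-\log J_s|\le C\Theta(y,s).$$
So the scales $s\le r/2$ with $2t\le J_s\le4t$ satisfy $\sum\Theta(y,s)\ge c$. By Lemma 3.3, one of them is heavy. Choose such an $s$.

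Use a $Q_{y,s}$-orthonormal basis of $\operatorname{span}(u_3,\dots,u_n)$. On $B_{10s}(y)\cap U_t$, its Gram matrix is at most $2I$ and has determinant $(J/J_s)^2\ge1/64$. Its inverse is therefore bounded there. Proposition 3.2 and the lower bound in (4.2) give
$$\int_{B_{10s}(y)\cap U_t}\Gamma''\le Cs^{n-2}\Theta(y,s)\le C\mu(B_{2s}(y)).$$
By Vitali's lemma, $\int_{U_t}\Gamma''\le C\mu(B^*)$. Summing over dyadic $t\le t_0$ gives
$$\int_{B\cap\{J\le t_0\}}J\Gamma''\le Ct_0\,\mu(B^*).$$
On $\{J>t_0\}$ we have $J\Gamma''\le Ct_0^{-1}\sum_{i\ge3}\Gamma(u_i)$. Choosing $t_0$ small proves (4.9).

**Step 4: split balls.** Fix a small $\epsilon_1>0$. Call a heavy pair $(y,s)$ *split* if
$$y\in B,\qquad s\le r/(2KL),\qquad\lambda_{n-2}(y,Ls)\le\eta\,\Theta(y,s).$$
Here $L,\eta,K$ are new parameters, to be chosen in this order in terms of $n$ and $\epsilon_1$. We show that (4.1) holds at a split pair, with $\epsilon_1$ in place of $\epsilon$.

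Normalize at $(y,s)$, with $u_3,\dots,u_n$ spanning the first $n-2$ eigendirections at $(y,Ls)$. For $\alpha=1,2$, let $X_\alpha=(\nabla u_\alpha)^T/|(\nabla u_\alpha)^T|$. Put $W=\frac12(W_{X_1}+W_{X_2})$. We claim that
$$W\simeq\tfrac12\nabla\operatorname{tr}E+O\Big(\sum_{i\ge3}\sum_b|\nabla E_{ib}|\Big).\tag{4.10}$$
The field $W$ is linear in $h_{abc}$. Its coefficients are smooth in $E$ and bounded by a power of $1+|E^{-1}|$. So it suffices to check (4.10) where $E=I$.

Work modulo the derivatives $\nabla E_{ib}$ with $i\ge3$. By (3.8), $h_{abc}\equiv0$ whenever at least two indices are $\ge3$, and $\nabla_i\operatorname{tr}E\equiv0$ for $i\ge3$. Harmonicity then gives $h_{11c}+h_{22c}\equiv0$. Hence
$$Z=\sum_{\alpha,i}(-h_{\alpha\alpha i}e_i+h_{i\alpha i}e_\alpha)\equiv0,$$
and
$$\begin{aligned}Y_{X_1}+Y_{X_2}&=(h_{212}-h_{221})e_1+(h_{121}-h_{112})e_2\\&\equiv\sum_{\alpha\le2}(h_{\alpha11}+h_{\alpha22})e_\alpha\equiv\tfrac12\nabla\operatorname{tr}E.\end{aligned}$$
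This proves (4.10).

Steps 1–3 also apply at $(y,s)$. By (4.9), we may replace $\int\phi\,d\mu$ by $-\int\langle\nabla\phi,W\rangle$. By (4.10), (3.7) and (3.9), we may replace this by $\frac12\int\phi\,\Delta\operatorname{tr}E$. By (2.1) and $\kappa s^2\le\eta\Theta(y,s)$, we may replace this by $\int\phi\,d\sigma_{y,s}$. The total error is at most
$$\big(C\epsilon'+CL^{-3/4}+C_{\epsilon',L}\sqrt\eta+o(1)\big)s^{n-2}\Theta(y,s).$$
Choose $\epsilon'$, then $L$, then $\eta$, so that the bracket is at most $\epsilon_1$.

**Step 5: stopping at the first split ball.** Let $(y,s)$ be heavy, with $y\in B$ and $s\le r/(2KL)$. Apply Lemma 3.1 at radius $Ls$ to the points of Step 1, chosen for $\bar w_{KL}$. It gives
$$\lambda_{n-2}(y,Ls)\le C_{K,L}\bar w_{KL}(y,s)+CK^{-2}(KL)^{1/4}\Theta(y,s).$$
Choose $K$ so that the last coefficient is at most $\eta/2$. If the pair is not split, then $\Theta(y,s)\le C_{\epsilon_1}\bar w_{KL}(y,s)$.

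Put $\mathsf m=r^{n-2}\Theta(x,r)$ and
$$G(y)=\sum_{s\le r,\ (y,s)\text{ not split}}\Theta(y,s).$$
Lemma 3.3, (4.3) and (4.4) give $\int_BG\,d\nu\le C_{\epsilon_1}\delta\,\mathsf m$. Divide $B$ into three sets.

*The set $U_0=\{G>\epsilon_1\}$.* Here $\nu(U_0)=o(1)\mathsf m$.

*The set $U_1$ of remaining points that have no split scale.* On $U_1$, (3.4) gives $|E-I|\le C\epsilon_1$. Therefore
$$d\sigma-d\mu=\big(|\nabla^2u|^2+O(\epsilon_1)\hat S\big)dV\quad\text{on }U_1,$$
and $|\nabla^2u|\le C|\nabla E|$ there, by (3.8). Test $\Delta E_{ab}$ against a cutoff times the truncation of $(E-I)_{ab}$ at height $C\epsilon_1$. This gives
$$\int_{U_1}|\nabla E|^2\le C\epsilon_1\int_{B^*}\big(|\Delta E|+r^{-1}|\nabla E|\big)\le C\epsilon_1\mathsf m.$$
Hence $|\mu-\sigma|(U_1)\le C\epsilon_1\mathsf m$.

*The rest, $U_2$.* For $y\in U_2$, let $s(y)$ be the largest split scale. By (3.4), $\sigma_{y,s(y)}=(1+O(\epsilon_1))\sigma$ as measures. Choose disjoint balls $B_{2s_j}(y_j)$, with $s_j=s(y_j)$, whose fivefold enlargements cover $U_2$. There are finitely many, because heavy radii are bounded below. Order them by nonincreasing radius. By (4.2),
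$$\sum_js_j^{n-2}\Theta(y_j,s_j)\le A\mu(B^*)\le C\mathsf m.$$

Take $1/s_j$-Lipschitz cutoffs $\psi_j$, equal to $1$ on $B_{10s_j}(y_j)$ and supported in $B_{20s_j}(y_j)$. Put $\chi_j=\max_{i\le j}\psi_i-\max_{i<j}\psi_i$, where the empty maximum is zero. Each $\chi_j$ is $2/s_j$-Lipschitz and supported in $B_{20s_j}(y_j)$. Their sum lies in $[0,1]$ and equals $1$ on $U_2$.

Apply Step 4 to each $\phi\chi_j$. Apply the bounds on $U_0$ and $U_1$ to $\phi(1-\sum\chi_j)$. We obtain
$$\Big|\int\phi\,d(\mu-\sigma)\Big|\le(C\epsilon_1+o(1))\mathsf m,$$
where $C$ depends only on $n$. This proves (4.1) and closes the induction. ∎

In particular, (4.3) and (4.9) hold at every admissible pair.

## 5. Proof of Theorem A

Put $k=n-2$. In this section $C$ may also depend on $v$.

### 5.1. The neck theorems

We use $(k,\beta,\eta)$-neck regions in the sense of [CJN, §2]. In a smooth manifold, such a region has the form
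$$\mathcal N=B_2(p)\setminus\bigcup_{z\in\mathcal C}\overline B_{r_z}(z),$$
where $\mathcal C$ is finite, $p\in\mathcal C$, and $z\mapsto r_z>0$ is $\beta$-Lipschitz. The following statements hold when $\mathrm{Ric}\ge-(n-1)\beta^2$, $|B_1(p)|\ge v$ and $\beta\le\beta(n,v,\eta,\epsilon)$.

**(N1) Decomposition** (Neck Decomposition Theorem, [CJN, §2]). Up to a null set, $B_1(p)$ is covered by sets $\mathcal N_a\cap B_{r_a}(x_a)$ and balls $B_{r_b}(x_b)$, with $\sum r_a^k+\sum r_b^k\le C_{\beta,\eta}$. Each $\mathcal N_a\subset B_{2r_a}(x_a)$ is a rescaled neck region. Each $B_{2r_b}(x_b)$ is $2\eta$-close, relative to its radius, to a ball about the vertex of a cone that splits off $\mathbb R^{n-1}$.

**(N2) Geometry** (part of the definition). For $z\in\mathcal C$ and $r_z\le s\le1/\beta$, the ball $B_s(z)$ is $\beta^2s$-close to a ball about the vertex of a cone that splits off $\mathbb R^k$. It is not $\eta s$-close to such a ball in a cone that splits off $\mathbb R^{k+1}$. If $B_{2s}(z)\subset B_2(p)$, the image of the spine $\mathbb R^k\times\{0\}$ lies within $10^{-10n}\omega_ns$ of $\mathcal C$.

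**(N3) Ahlfors regularity** (Neck Structure Theorem, [CJN, §2]). Let $\mathfrak m$ be the measure with mass $r_z^k$ at each $z\in\mathcal C$. If $s\ge r_z$ and $B_{2s}(z)\subset B_2(p)$, then $cs^k\le\mathfrak m(B_s(z))\le Cs^k$.

**(N4) Splitting** ([CJN, Proposition 9.3], applied to the neck restricted to a smaller ball). Let $x\in\mathcal C$, $R\ge r_x$ and $B_{4R}(x)\subset B_2(p)$. There are an $\epsilon$-splitting map $u'':B_{2R}(x)\to\mathbb R^k$ and a set $\mathcal G\subset\mathcal C\cap B_R(x)$ with $\mathfrak m(B_R(x)\setminus\mathcal G)\le\epsilon R^k$. The map $u''$ is also $\epsilon$-splitting on $B_s(z)$ whenever $z\in\mathcal G$ and $r_z\le s\le R/2$.

An $\epsilon$-splitting map is, in particular, harmonic with $\operatorname{av}|E''-I|\le C\epsilon$.

We choose small parameters in the order $\epsilon'(n)$, $\delta(n)$, $\eta$, $\zeta$, $\epsilon$, $\beta$. After covering and rescaling, we may assume the hypotheses above, with $\kappa=(n-1)\beta^2$. It suffices to bound $\mu(B_1(p))$.

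For small $\eta$, the balls $B_{2r_b}(x_b)$ are almost Euclidean, so (4.2) gives $\mu(B_{r_b}(x_b))\le Cr_b^k$. By (N1), it remains to prove $\mu(\mathcal N\cap B_1(p))\le C$ for one neck.

### 5.2. The estimate on a neck

Up to errors that vanish with $\beta$, the cones in (N2) are products of $\mathbb R^k$ with flat two-dimensional cones of angle in $[c,2\pi-c_\eta]$. The spine is their singular set, so the spines of overlapping comparable balls agree up to such errors.

Put $d=d(\cdot,\mathcal C)$. Call $y$ *regular* if $y\in B_s(z)$ and $d(y)\ge s/1000$ for some $z\in\mathcal C$ and $s\ge r_z$ with $B_{2s}(z)\subset B_2(p)$. By (N2), such a point has distance at least $d(y)/2$ from the spine. For small $\zeta$ and $\beta$, it has a $\delta$-chart at scale $128\zeta d(y)$. Thus
$$\mu(B_{40\zeta d(y)}(y))\le Cd(y)^k\qquad(y\text{ regular}).\tag{5.1}$$

Let $\Lambda$ be the supremum of $r^{-k}\mu(\mathcal N\cap B_r(x))$ over $x\in\mathcal C$ and $r>0$ with $d(x,p)+100r\le2$. It is finite by smoothness. We will prove
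$$\Lambda\le C+\Lambda/2.\tag{5.2}$$
This suffices. Indeed, points of $\mathcal N\cap B_1(p)$ with $d\ge10^{-3}$ are regular. The others are covered by boundedly many balls of radius $1/200$ that occur in the supremum.

Fix a ball occurring in the supremum. We may assume $r\ge r_x$, and we rescale so that $r=1$. The same covering argument, with balls of radius $1/2$, gives
$$\mu(\mathcal N\cap B_3(x))\le C+C(n)\Lambda.\tag{5.3}$$
Take $u''$ and $\mathcal G$ from (N4), with $R=20$. Put
$$D(y)=\min_{z\in\mathcal G}\big(d(y,z)+r_z\big).$$
By (N3), $\mathcal G$ meets $B_1(x)$. Hence $D\le6$ on $B_3(x)$.

**The part where $D>10d$.** Let $y\in\mathcal N\cap B_1(x)$ satisfy $D(y)>10d(y)$. Let $z\in\mathcal C$ be nearest to $y$, and put $\rho_z=d(z,\mathcal G)\le3$. Then $r_z\le d(y)$, and
$$9d(y)<D(z)\le(1+\beta)\rho_z+r_z.$$
So $\rho_z\ge4d(y)\ge4r_z$. The ball $B_{\rho_z}(z)$ contains $y$ and misses $\mathcal G$. By (N3) and (N4), any disjoint family of these balls has $\sum\rho_z^k\le C\epsilon$. In particular, their fivefold enlargements occur in the supremum. Vitali's lemma gives
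$$\mu\big(\mathcal N\cap B_1(x)\cap\{D>10d\}\big)\le C\epsilon\Lambda.\tag{5.4}$$

**A covering of the remaining part.** Let $\phi$ be the product of a cutoff in $d_x$ and a cutoff in $D/d$. Choose them so that $\phi=1$ on $B_1(x)\cap\{D\le10d\}$, with support in $B_2(x)\cap\{D\le20d\}$. Then
$$|\nabla\phi|\le C+Cd^{-1}1_{\{10d\le D\le20d\}}.$$
Every $y\in\operatorname{supp}\phi$ is regular: take $z\in\mathcal G$ realizing $D(y)$, and $s=\frac32D(y)$. Moreover, $u''$ is $\epsilon$-splitting on this ball $B_s(z)$.

Choose a maximal disjoint family of balls $B_{t_j}(y_j)$, where $y_j\in\operatorname{supp}\phi$, $d_j=d(y_j)$ and $t_j=\zeta d_j$. The balls $B_j=B_{5t_j}(y_j)$ cover $\operatorname{supp}\phi$. The balls $B_j^*=B_{40t_j}(y_j)$ have overlap at most $C(n)$. We claim that
$$\sum_jd_j^{k+1}\le C,\qquad\sum_{D(y_j)\ge5d_j}d_j^k\le C,\qquad\sum_{B_j^*\not\subset\mathcal N}d_j^k\le C.\tag{5.5}$$

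Let $z_j\in\mathcal C$ be nearest to $y_j$. Then $\mathfrak m(B_{d_j}(z_j))\ge cd_j^k$, by (N3) or by the atom at $z_j$. These balls have bounded overlap within each dyadic range of $d_j$, which proves the first bound.

If $D(y_j)\ge5d_j$, then $3d_j\le D\le22d_j$ on $B_{d_j}(z_j)$. These balls therefore have bounded overlap across all ranges, which proves the second bound.

Finally, $D\ge r_z/2$ and $d\le r_z$ on $\overline B_{r_z}(z)$. If $B_j^*$ meets this ball, then $d_j$ is comparable to $r_z$. Each $z$ accounts for boundedly many $j$, and the third bound follows from (N3).

**A unit field on the level surfaces.** In a limit as $\epsilon,\beta\to0$, the components of $u''$ have parallel gradients on a ball about the vertex of the cone. The holonomy is nontrivial, so these gradients are tangent to the $\mathbb R^k$ factor.

By compactness, we can therefore complete $u''$ on $B_{10^5t_j}(y_j)$ by harmonic functions $u_1^j,u_2^j$ that approximate flat coordinates of the two-dimensional factor. Choose the first coordinate to point radially away from the spine at $y_j$.

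For neighbouring balls, the radial directions differ by $O(\zeta)$. Hence, if $f$ is any convex combination of the functions $u_1^i$ with $B_i^*\cap B_j^*\ne\emptyset$, then $(f,u_2^j,u'')$ is a $\delta$-chart at $y_j$ at scale $128t_j$.

Take a smooth partition of unity $\psi_i$ on $\bigcup B_j$, with $\psi_i$ supported in $B_i^*$ and $|\nabla\psi_i|\le C/t_i$. Put $X_0=\sum\psi_i\nabla u_1^i$. At each point, $X_0$ equals the gradient of one such convex combination. By (3.6), $X_0^T\ne0$. Set $X=X_0^T/|X_0^T|$.

Let $\mathcal M_j$ be the maximal function, over radii at most $5t_j$, of the sum of the Hessian norms of the neighbouring charts. Apply (3.6) at each point of $B_j$ to the corresponding convex combination. It gives
$$|W_X|\le C(1+t_j\mathcal M_j)^{C\delta}(t_j^{-1}+\mathcal M_j)\le Ct_j^{-1}(1+t_j\mathcal M_j)^2.$$
By the $L^2$ maximal inequality, $\int_{B_j}|W_X|\le Ct_j^{k+1}$. The first two bounds in (5.5) then give
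$$\Big|\int\phi\operatorname{div}W_X\Big|\le\int|\nabla\phi||W_X|\le C.$$

**Conclusion.** Apply (4.9) in each chart, at radius $t_j$. Normalizing $u''$ there leaves $\Gamma''$ unchanged and multiplies $J$ by $1+O(\delta)$. This only adds $C(n)\delta\mu(B_j^*)$ to the estimate. Lemma 2.2 and bounded overlap give
$$\int\phi\,d\mu\le C+C(n)\epsilon'\mu\Big(\bigcup_jB_j^*\Big)+C\int_{B_3(x)}\sum_{i\ge3}\Gamma(u_i).$$
The last integral is bounded, by (2.4). By (5.1), (5.3) and the third bound in (5.5), $\mu(\bigcup B_j^*)\le C+C(n)\Lambda$. Adding (5.4), we obtain
$$\mu(\mathcal N\cap B_1(x))\le C+\big(C(n)\epsilon'+C\epsilon\big)\Lambda.$$
This proves (5.2), and hence Theorem A. ∎

## 6. Proof of Theorem B

Take $\kappa=0$, scale so that $r=1$, and put $\gamma=1-V_M$. If $\gamma=0$, then $M=\mathbb R^n$. So assume $\gamma>0$.

Bishop–Gromov gives $\mathcal D\le C\gamma$ at all points and radii. If $\gamma$ is small, there are $\delta$-charts at $p$ at every scale, with $\delta\to0$ as $\gamma\to0$. Choose a chart at a sufficiently large dyadic scale. Then, in the original units, $\Theta(p,\rho)\le C\gamma$ for $\rho\le1/\gamma$. Now (4.2) proves part 1 for $\gamma\le c(n)$. Theorem A proves it for $\gamma\ge c(n)$.

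For part 2, consider any sequence of such pointed manifolds with $\gamma\to0$. Define $\theta_\gamma$ and $b_\gamma$ by
$$I_p(\rho)=2n\omega_n\gamma\rho^{n-2}\theta_\gamma(\rho),\qquad\frac{d}{d\rho}|B_\rho(p)|=n\omega_n\rho^{n-1}(1-\gamma b_\gamma(\rho)).$$
The functions $\theta_\gamma$ are uniformly bounded, and $\rho^{n-2}\theta_\gamma$ is nondecreasing. The functions $b_\gamma$ are nondecreasing, with values in $[0,1]$. By Helly's theorem, a subsequence converges almost everywhere to limits $\theta$ and $b$. We show that
$$\theta\text{ is nondecreasing},\qquad\theta=(\rho b)'.\tag{6.1}$$

Normalize $u$ at $(p,1)$, with $u(p)=0$, and put $e=\operatorname{tr}E-n$. All integrals below are over a fixed large ball. There, Section 3 gives
$$E\le(1+O(\gamma))I,\qquad\int|E-I|=O(\gamma),\qquad\int|E-I|^2=o(\gamma).$$

The maps $u$ converge to an isometry of $\mathbb R^n$, and they are local diffeomorphisms by (3.6). They are also injective: two points at distance $s$ are separated by the chart normalized at radius $4s$ about one of them, which is almost isometric at that scale. The change of variables formula therefore gives, for $\psi\in C_c^\infty(\mathbb R^n)$,
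$$\int\psi(u)\big(1+\tfrac12e\big)=\int_{\mathbb R^n}\psi+o(\gamma).\tag{6.2}$$
Write $\Delta_0$ for the Euclidean Laplacian, and sum over repeated indices. Since $\Delta(\psi(u))=\psi_{ab}(u)E_{ab}$,
$$\int\psi(u)\Delta E_{ab}=\int(\Delta_0\psi)(u)(E-I)_{ab}+o(\gamma).\tag{6.3}$$
Theorem 4.1 gives
$$\int\psi(u)\,d\mu=\tfrac12\int\psi(u)\,\Delta e+o(\gamma).\tag{6.4}$$

**Monotonicity.** Let $\chi\in C_c^\infty(\mathbb R^n)$ and $\psi=\Delta_0\chi$. From $\int\psi_{ab}(u)E_{ab}=0$ and (6.2),
$$\int\psi_{ab}(u)(E-I)_{ab}=-\int(\Delta_0\psi)(u)=\tfrac12\int(\Delta_0\psi)(u)\,e+o(\gamma).$$
By (6.3), it follows that
$$\int(\Delta_0\chi\,I_{ab}-2\chi_{ab})(u)\,\Delta E_{ab}=o(\gamma).$$
Choose $\nabla\chi(\xi)=\varphi(|\xi|)\xi$, where $\varphi$ is smooth, nonincreasing, compactly supported, and constant near $0$. With $\rho=|\xi|$,
$$\Delta_0\chi\,I-2\nabla^2\chi\ge\big((n-2)\varphi+\rho\varphi'\big)I.$$
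The matrix $\Delta E$ is nonnegative. Hence (6.4) gives
$$\int\big((n-2)\varphi+\rho\varphi'\big)(|u|)\,d\mu\le o(\gamma).$$
Divide by $\gamma$ and pass to the limit. Since $-\varphi'$ is an arbitrary nonnegative test function on $(0,\infty)$, this says that $\theta'\ge0$.

**The volume identity.** Put $q=(|u|^2-d_p^2)/2$. Then $q\to0$ uniformly and $q\le O(\gamma)$. Also $\Delta q=e+m_p$, and $m_p$ has local mass $O(\gamma)$.

Apply (6.2) to a nonincreasing function of $|\xi|^2$ whose derivative is negative on a given bounded range. Since $0\le b_\gamma\le1$ and $q\le O(\gamma)$, this gives $\int|q|=O(\gamma)$ locally. Hence $\int q^2=o(\gamma)$.

Let $\Phi\in C_c^\infty([0,\infty))$, and put
$$\mathcal L\Phi=2t\Phi''+n\Phi',\qquad\Psi=\mathcal L\Phi-2\Phi',\qquad\text{so that}\quad\Psi'=\mathcal L(\Phi').$$
Evaluate these functions at $t=d_p^2/2$ on $M$, and at $t=|\xi|^2/2$ on $\mathbb R^n$. Taylor expansion in (6.2) gives
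$$\int\Psi'q+\tfrac12\int\Psi e=\gamma\int_{\mathbb R^n}b_\gamma\Psi+o(\gamma).$$
On $M$ we have $\Delta\Phi=\mathcal L\Phi-\Phi'm_p$. Using this identity for $\Phi'$ and for $\Phi$, we get
$$\int\Psi'q=\int\Phi'e+\int\Phi'\,dm_p+o(\gamma),\qquad\int\Phi'\,dm_p=-\gamma\int_{\mathbb R^n}b_\gamma\mathcal L\Phi.$$
Together with (6.3) and (6.4), these yield
$$\int\Phi\,d\mu=\tfrac12\int e\,\mathcal L\Phi+o(\gamma)=2\gamma\int_{\mathbb R^n}b_\gamma(\mathcal L\Phi-\Phi')+o(\gamma).$$
With $\varphi(\rho)=\Phi(\rho^2/2)$, the limiting identity is
$$-\int_0^\infty\theta\,\rho^{n-2}\varphi'\,d\rho=\int_0^\infty\rho b\,(\rho^{n-2}\varphi')'\,d\rho.$$
This completes the proof of (6.1).

Since $0\le b\le1$, (6.1) gives $b(\rho)=\rho^{-1}\int_0^\rho\theta$. Monotonicity of $\theta$ then gives $b\le\theta\le1$ almost everywhere. Comparing with radii just above and just below $1$, we conclude that
$$\limsup\theta_\gamma(1)\le1,\qquad\liminf\theta_\gamma(1)\ge b(1-)\ge\int_0^1n\rho^{n-1}b\,d\rho=\lim\frac{1-v_p(1)}\gamma.$$
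So no sequence with $\gamma\to0$ can violate either inequality of part 2 for a fixed $\epsilon$. ∎
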